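\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode,tcolorbox}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}{Main Problem}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\viol}{viol}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Bell}{Bell}
\DeclareMathOperator{\area}{area}

\title{A complete enumeration of holographic entropy inequalities\\
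and the complexity of their classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that lists all holographic entropy inequalities with $M$ terms on the left-hand side, for any number of parties and whether or not they have a contraction map. Its running time, $2^{(1/2+o(1))M2^M}$, is essentially the square root of that of the partial cube method of Bao, Furuya and Naskar, and we show that the exponent is optimal. We then determine the cost of two other forms of the classification problem. Deciding whether a single inequality is valid is EXPTIME-complete. The number of facets of the $n$-party holographic entropy cone, the number of its extreme rays, and the number of terms in its longest facet inequality are all $2^{2^{\Theta(2^n/\sqrt n)}}$. Graph models need $2^{\Theta(2^n/\sqrt n)}$ vertices in the worst case, where the previous lower bound was $2^{\Omega(n)}$. The main tool is a correspondence between faces of the cone and linear programs with doubly exponentially many variables.
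\end{abstract}

\section{Introduction}

The entropies of the parts of a quantum system cannot be chosen freely. Every state satisfies \cite{AL,LR}
\begin{align}
S(A)+S(B)&\geq S(AB) &&\text{(Subadditivity)},\\
S(AB)+S(BC)&\geq S(B)+S(ABC) &&\text{(Strong subadditivity)}.
\end{align}
Static states with a semiclassical gravity dual are more constrained. At leading order their entropies are given by the Ryu-Takayanagi (RT) formula \cite{RT},
\begin{equation}\label{eq:RT}
S(A)=\frac{\area\gamma_A}{4G_N},
\end{equation}
where $\gamma_A$ is the smallest bulk surface homologous to $A$. A linear inequality implied by \eqref{eq:RT} is called a \emph{holographic entropy inequality} (HEI). The first example found to fail for general quantum states was the monogamy of mutual information \cite{MMI},
\begin{equation}
S(AB)+S(AC)+S(BC)\geq S(A)+S(B)+S(C)+S(ABC)\qquad\text{(MMI)}.
\end{equation}
The $n$-party HEIs cut out the \emph{holographic entropy cone} (HEC) $\cC_n$, which is rational, polyhedral and full-dimensional \cite{HEC,AHC}.

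The cone is known for $n\leq5$ \cite{HEC,five}. Beyond that, there are many six-party facets \cite{six} and two infinite families \cite{CLY}. Ju and Czech recently found seven-party facets that are not superbalanced, which overturned several structural conjectures \cite{JC}.

Bao, Furuya and Naskar \cite{BFN} proposed to classify HEIs by the number $M$ of terms on the left-hand side (LHS) instead of by $n$. They gave an algorithm for the HEIs that can be proved by a \emph{contraction map}. It runs through the partitions of the $M$-dimensional hypercube and keeps those whose quotient is a partial cube. Its cost is governed by the Bell number $\Bell(2^M)=2^{(1-o(1))M2^M}$. They also argued that every HEI has a contraction map \cite{BFN,BFN2}. Grimaldi, Headrick, Hubeny and Shteyner \cite{GHHS} have since given a counterexample, and proved that completeness is restored if the map may take real values. Their theorem reduces the validity of one inequality to a linear program of size exponential in $M$.

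These works leave open how much of this cost is unavoidable. Avis and Hern\'andez-Cuenca asked for the complexity of deciding validity, and whether graphs with $2^{\mathrm{poly}(n)}$ vertices realize all of $\cC_n$ \cite[Problems 1 and 2]{AHC}. The second question also appears in computer science, as the problem of the size of \emph{mimicking networks} \cite{HKNR}. The known upper bound is $2^{O(2^n/\sqrt n)}$ \cite{KR,AHC}, and to our knowledge the best lower bounds are $2^{\Omega(n)}$ \cite{KR,KRika,KPZ}. The vertex-merging procedure behind the upper bound can leave doubly exponentially many vertices \cite{KPZ}, but this does not exclude smaller graphs built in other ways.

In this paper we solve the enumeration problem of \cite{BFN} for all HEIs, with the optimal leading exponent. We then prove that validity is EXPTIME-complete, and we find the order of growth of the iterated logarithms that measure the size of $\cC_n$. In particular, the classification by $M$ reaches all facets of $\cC_n$ only when $M$ is \emph{triply} exponential in $n$, and the doubly exponential bound on graph models is tight up to a constant in the exponent.

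Section \ref{sec:problem} states the problems and results and gives the enumeration algorithm. Section \ref{sec:embed} shows that faces of the HEC encode very large linear programs. Section \ref{sec:apps} applies this to two particular programs and proves the remaining results. Section \ref{sec:disc} discusses consequences and limitations. A combinatorial lemma is proved in appendix \ref{app:zigzag}. Logarithms are to base $2$.

\section{The problem statement: Find all inequalities, with or without contraction maps}\label{sec:problem}

We work with graph models, whose entropy vectors are exactly the points of $\cC_n$ \cite{HEC}. A \emph{graph model} is a finite undirected graph with non-negative edge weights and $n+1$ boundary vertices, one for each party and one for the purifier $O$. We count $O$ as a party when convenient. The \emph{weight} $|\partial W|$ of a vertex set $W$ is the total weight of the edges with exactly one end in $W$. The entropy $S(X)$ is the least weight of a vertex set whose boundary vertices are exactly $X$. Complementary sets of parties have equal entropy, so any rational inequality can be written as
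\begin{equation}\label{eq:ineq}
\sum_{u=1}^M S(L_u)\geq\sum_{v=1}^N S(R_v),
\end{equation}
where terms may repeat, no term contains $O$, and the $R_v$ are non-empty. We allow empty $L_u$, so that a given $M$ also covers shorter inequalities.

\subsection{Problem statements and results}

Each party has an \emph{occurrence bitstring} in $\{0,1\}^M$ that records which $L_u$ contain it, and one in $\{0,1\}^N$ for the right-hand side (RHS). Suppose two parties have the same LHS bitstring. The graph consisting of one edge between them has LHS zero, so in an HEI they also have the same RHS bitstring. Merging two parties that always occur together does not affect validity. We may therefore identify the parties with a set $T\subseteq\{0,1\}^M$ containing $O=0^M$, and take $L_u=\{x\in T:x_u=1\}$. Let $\cH_M$ be the set of HEIs of this form, up to reordering of the terms on each side.

\begin{tcolorbox}[colback=blue!5!white,colframe=blue!75!black,title=Main Problems,fonttitle=\bfseries]
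\begin{problem}[Fixed number of terms]\label{prob:M}
Given $M$, list $\cH_M$.
\end{problem}
\begin{problem}[One inequality]
Given an inequality \eqref{eq:ineq}, decide whether it is an HEI.
\end{problem}
\begin{problem}[Fixed number of parties]
Given $n$, determine how many facets and extreme rays $\cC_n$ has, and how large the corresponding inequalities and graphs must be.
\end{problem}
\end{tcolorbox}

Our answers are the following three theorems.

\begin{theorem}[Optimal enumeration]\label{thm:enum}
A deterministic algorithm lists $\cH_M$ in time $2^{M2^{M-1}+O(\sqrt M\,2^M)}$. Moreover, $|\cH_M|\geq2^{M2^{M-1}-O(2^M\log M)}$.
\end{theorem}

\begin{theorem}[Complexity of validity]\label{thm:exp}
Deciding whether an inequality \eqref{eq:ineq}, given as a list of its terms, is an HEI is EXPTIME-complete under polynomial-time reductions. This remains true for $n=O(\log M)$.
\end{theorem}

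\begin{theorem}[Size of the cone]\label{thm:size}
Let $F_n$ and $E_n$ be the numbers of facets and extreme rays of $\cC_n$. Let $M_n$ be the largest $M$ among the facet inequalities, each written with coprime integer coefficients and no term on both sides. Let $V_n$ be the least number such that every extreme ray has a graph model with at most $V_n$ vertices. Then each of
\begin{equation}
\log\log F_n,\qquad\log\log E_n,\qquad\log\log M_n,\qquad\log V_n
\end{equation}
is $\Theta(2^n/\sqrt n)$ as $n\to\infty$.
\end{theorem}

\subsection{Contraction maps and real contraction maps}

Let $H_M$ be the hypercube graph on $\{0,1\}^M$.

\begin{definition}[Real contraction map \cite{GHHS}]
A real contraction map for \eqref{eq:ineq} is a map $f:\{0,1\}^M\to[0,1]^N$ that sends the LHS bitstring of each party to its RHS bitstring and satisfies $\|f(x)-f(x')\|_1\leq1$ on every edge $xx'$ of $H_M$.
\end{definition}

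The contraction maps of \cite{HEC,BFN} are those with values in $\{0,1\}^N$.

\begin{theorem}[Completeness {\cite[sections 6 and 7]{GHHS}}]\label{thm:real}
Inequality \eqref{eq:ineq} is an HEI if and only if it has a real contraction map.
\end{theorem}

With one extra variable for each absolute value, the existence of $f$ is a linear program. Validity can therefore be decided in time polynomial in $2^M$, $N$ and $n$.

\subsection{An optimal algorithmic solution to main problem \ref{prob:M}}

Theorem \ref{thm:real} tests a candidate, so what we need is a short list of candidates that misses no HEI. We obtain it by evaluating an unknown HEI on two graphs: $H_M$ itself and a fixed Hamiltonian path of $H_M$, such as the Gray code. A \emph{candidate} consists of the following data.
\begin{enumerate}
\item A set $T\subseteq\{0,1\}^M$ containing $0^M$.
\item A sequence of non-empty subsets of $\{0,1\}^M$, whose sizes $k_j$ satisfy
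\begin{equation}\label{eq:small}
k_j\leq2^{M-\sqrt M},\qquad\sum_jk_j\log(2^M/k_j)\leq M2^{M-1}.
\end{equation}
\item A sequence of $N'=\lfloor M2^{\sqrt M}\rfloor$ cuts of the Hamiltonian path, possibly trivial, with fewer than $2^M$ cut edges in total.
\end{enumerate}
Each subset in item 2 and each cut in item 3 splits $T$ in two. The part that does not contain $0^M$, if it is non-empty, becomes an RHS term.

\begin{algorithm}
\caption{All HEIs with $M$ terms on the LHS.}\label{alg:all}
\begin{algorithmic}[1]
\For{each candidate}
\State Form its inequality and solve the linear program of theorem \ref{thm:real}.
\If{the program is feasible}
\State Save the least representative under permutations of the $M$ coordinates.
\EndIf
\EndFor
\State Sort the saved inequalities and remove duplicates.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of theorem \ref{thm:enum}]
\emph{Completeness.} Take an element of $\cH_M$ and evaluate it on $H_M$, with unit weights and boundary vertices $T$. The coordinate cuts bound the LHS by $M2^{M-1}$. For each $R_v$ choose a minimum cut, and let $W_v$ be its smaller side and $k_v=|W_v|$. Validity and the edge-isoperimetric inequality $|\partial W|\geq|W|\log(2^M/|W|)$ \cite{Harper} give
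\begin{equation}
\sum_vk_v\log(2^M/k_v)\leq M2^{M-1}.
\end{equation}
The sets with $k_v\leq2^{M-\sqrt M}$ thus form a sequence as in item 2. Each remaining term contributes at least $k_v>2^{M-\sqrt M}$ to the sum, so at most $N'$ terms remain. Now evaluate the inequality on the Hamiltonian path with unit weights. The coordinate cuts bound the LHS by $2^M-1$, so minimum cuts of the path for the remaining terms form a sequence as in item 3. Hence every HEI is a candidate, and algorithm \ref{alg:all} outputs exactly $\cH_M$.

\emph{Running time.} Item 1 has at most $2^{2^M}$ choices. By \eqref{eq:small}, $\sum_jk_j\leq k_*:=\sqrt M\,2^{M-1}$, so there are at most $2^{k_*}$ sequences of sizes. For each of them, the number of sequences of subsets is at most
\begin{equation}
\prod_j(e2^M/k_j)^{k_j}\leq e^{k_*}\,2^{M2^{M-1}}.
\end{equation}
A cut of a path is determined by its edges. Item 3 therefore selects fewer than $2^M$ of at most $N'2^M$ objects, in at most $(eN')^{2^M}=2^{O(\sqrt M\,2^M)}$ ways. Each candidate is processed in time $2^{O(M\log M)}$, which gives the stated bound.

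\emph{Lower bound.} We vary the star graph construction of \cite[appendix B]{BFN}. Let $T$ be the bitstrings of even weight, and let the $R_v$ be the blocks of any partition of $T\setminus\{0^M\}$. Send $R_v$ to the $v$-th unit vector and all other bitstrings to $0^N$. Every edge of $H_M$ has an end of odd weight, so this is a contraction map. Hence $|\cH_M|\geq\Bell(2^{M-1}-1)/M!$, and the claim follows from $\log\Bell(k)=k\log k-O(k\log\log k)$.
\end{proof}

\section{Linear programs from faces of the holographic entropy cone}\label{sec:embed}

The idea behind the other two theorems is as follows. Split the parties into two groups and consider the RT surface between them. On a suitable face of the HEC, each piece of this surface carries a bitstring, with one bit for each of exponentially many subregions. The entropies then measure how area is distributed over the doubly exponentially many bitstrings. By saturating instances of MMI, we can impose doubly exponentially many linear constraints on that distribution.

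\subsection{Cutting a graph along an RT surface}

Split the $n+1$ parties into groups $A$ and $B$, and put $s=S(A)=S(B)$. For $C\subseteq A$ and $D\subseteq B$, write $\bar C=A\setminus C$ and $\bar D=B\setminus D$, and define
\begin{align}
d(C,D)&=s+S(CD)-\tfrac12\big[S(C)+S(\bar C)+S(D)+S(\bar D)\big],\\
\tau(C,D)&=d(C,D)+d(\bar C,D)-s.
\end{align}
Both are linear in the entropy vector. The second is the slack of MMI for $C,\bar C,D$.

\begin{definition}[Neck]
A set $\Gamma$ of non-boundary vertices is a neck if the following hold. The graph is the union of edge-disjoint graphs $G_A\supseteq A$ and $G_B\supseteq B$ whose common vertices are $\Gamma$. Each $v\in\Gamma$ has exactly one edge in $G_A$ and one in $G_B$, both of weight $w_v$ and both leaving $\Gamma$. Finally, $\sum_{v\in\Gamma}w_v=s$.
\end{definition}

Subdividing the edges of a minimum cut for $A$ produces a neck and changes no entropy. For $Y\subseteq\Gamma$, write $\bar Y=\Gamma\setminus Y$ and $w(Y)=\sum_{v\in Y}w_v$. Let $\tilde g_C(Y)$ be the least weight in $G_A$ of a vertex set $W$ with $W\cap(A\cup\Gamma)=C\cup Y$. Let $g_C$ be $\tilde g_C$ shifted by the constant that makes
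\begin{equation}\label{eq:norm}
g_C(\emptyset)+g_C(\Gamma)=s.
\end{equation}
Define $\tilde h_D$ and $h_D$ from $G_B$ in the same way, and put
\begin{equation}
\sigma_C(Y)=g_C(Y)+g_C(\bar Y)-s,\qquad\epsilon_D=\min_Yh_D(Y).
\end{equation}

\begin{lemma}\label{lem:neck}
For any neck, the following hold.
\begin{enumerate}
\item[(i)] $d(C,D)=\min_Y[g_C(Y)+h_D(Y)]$, $\;g_{\bar C}(Y)=g_C(\bar Y)$, and $g_\emptyset(Y)=w(Y)$.
\item[(ii)] Each function $g$ among the $g_C$ and $h_D$ satisfies
\begin{equation}\label{eq:two}
|g(Y)-g(Z)|\leq w(Y\sd Z)\leq g(Y)+g(Z).
\end{equation}
In particular, $g\geq0$.
\item[(iii)] $0\leq d(C,D)\leq s$ and $0\leq\tau(C,D)\leq s$.
\item[(iv)] $h_D$ has a smallest minimizer $Y_D$. If $D\subseteq D'$, then $Y_D\subseteq Y_{D'}$. For every $C$,
\begin{equation}\label{eq:probe}
|d(C,D)-g_C(Y_D)|\leq\epsilon_D,\qquad|\tau(C,D)-\sigma_C(Y_D)|\leq2\epsilon_D.
\end{equation}
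\end{enumerate}
\end{lemma}

\begin{proof}
Gluing cuts gives $S(CD)=\min_Y[\tilde g_C(Y)+\tilde h_D(Y)]$, and complementing them gives $\tilde g_{\bar C}(Y)=\tilde g_C(\bar Y)$. Moving $v\in\Gamma$ across a cut of $G_A$ or $G_B$ changes its weight by at most $w_v$. This proves the first inequality in \eqref{eq:two}.

We have $\tilde h_\emptyset(\emptyset)=\tilde g_A(\Gamma)=0$ and $s\leq\tilde g_A(\Gamma)+\tilde h_\emptyset(\Gamma)$. The inequality just proved then forces $\tilde h_\emptyset(Y)=w(Y)$. It also gives $S(C)=\min_Y[\tilde g_C(Y)+w(Y)]=\tilde g_C(\emptyset)$, and hence $S(\bar C)=\tilde g_C(\Gamma)$. Thus $g_C=\tilde g_C-\frac12[S(C)+S(\bar C)-s]$. The same holds with the sides exchanged, and (i) follows.

Cut weight is submodular. Taking the intersection and the union of optimal vertex sets, we obtain for $D\subseteq D'$
\begin{equation}\label{eq:sub}
h_D(Y)+h_{D'}(Z)\geq h_D(Y\cap Z)+h_{D'}(Y\cup Z),
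\end{equation}
and likewise on the other side. In particular each $g$ is submodular, so
\[
g(Y)+g(Z)\geq\big[g(\emptyset)-w(Y\cap Z)\big]+\big[g(\Gamma)-w(\bar Y\cap\bar Z)\big]=w(Y\sd Z).
\]
This completes (ii).

For (iii), non-negativity of $g_C$ and $h_D$ gives $d\geq0$. Averaging the choices $Y=\emptyset,\Gamma$ in (i) gives $d\leq s$, and so $\tau\leq s$. If $Y$ and $Z$ attain $d(C,D)$ and $d(\bar C,D)$, then \eqref{eq:two} bounds the sum of these two quantities below by $w(Y\sd\bar Z)+w(Y\sd Z)=s$. Hence $\tau\geq0$.

By \eqref{eq:sub}, the intersection of a minimizer of $h_D$ with a minimizer of $h_{D'}$ minimizes $h_D$. This gives the first two claims of (iv). By \eqref{eq:two}, every $Z$ satisfies
\[
g_C(Z)+h_D(Z)\geq\big[g_C(Y_D)-w(Z\sd Y_D)\big]+\big[w(Z\sd Y_D)-\epsilon_D\big],
\]
while $Z=Y_D$ gives the value $g_C(Y_D)+\epsilon_D$. This proves the first bound in \eqref{eq:probe}. Adding it for $C$ and $\bar C$ proves the second.
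\end{proof}

The next lemma lets $k$ conditions control as many as $2^{2^k}$ subsets of the neck. Its proof uses the standard nesting property of maximum flows \cite{Megiddo,FH}.

\begin{lemma}\label{lem:bool}
If $Z$ is obtained from $Y_1,\dots,Y_k\subseteq\Gamma$ by unions, intersections and complements, then $\sigma_C(Z)\leq2\sum_j\sigma_C(Y_j)$.
\end{lemma}

\begin{proof}
In $G_A$, take a maximum flow from $C$ to $\bar C\cup\Gamma$. It saturates the edges leaving some minimum cut $W_0$. Augment it along shortest residual paths to a maximum flow from $C\cup\Gamma$ to $\bar C$. No residual arc leaves $W_0$, so these paths avoid $W_0$, and the flux out of $C$ does not change. Writing $\varphi(X)$ for the net flux out of $X$, we have
\[
\varphi(C)=\tilde g_C(\emptyset),\qquad\varphi(C\cup\Gamma)=\tilde g_C(\Gamma).
\]
If $W\cap(A\cup\Gamma)=C\cup Y$, then the arcs leaving $W$ have total residual capacity $|\partial W|-\varphi(C\cup Y)$. The minimum over such $W$ is $\res(Y):=\tilde g_C(Y)-\varphi(C\cup Y)$. Since $\varphi$ is additive,
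\[
\res(Y)+\res(\bar Y)=\sigma_C(Y).
\]
Express $Z$ by unions and intersections of the $2k$ sets $Y_j,\bar Y_j$, and apply the same operations to their minimizing vertex sets. The result is a set $W$ with $W\cap(A\cup\Gamma)=C\cup Z$. Any arc leaving $W$ leaves at least one of the $2k$ vertex sets, and residual capacities are non-negative. Hence $\res(Z)\leq\sum_j\sigma_C(Y_j)$. The same bound holds for $\bar Z$.
\end{proof}

\subsection{Bitstrings from graphs and graphs from bitstrings}

\begin{definition}[Readout]
A readout consists of the following.
\begin{itemize}
\item A finite set $\cI$ of bits, a subset $\cI_0\subseteq\cI$ of control bits, and tests $(t_i,J_i)$ for $i=1,\dots,q$, where $t_i\in\cI$ and $\emptyset\neq J_i\subseteq\cI$.
\item Sets $D_b\subseteq B$ for $b\in\cI$, and one more set $D_*\subseteq B$ that is incomparable with each of them. All these sets contain one fixed party of $B$ and omit another.
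\item Distinct sets $C_a$ for $a\in\cI_0\cup\{*\}$ and $K_0,\dots,K_q$. All are subsets of $A$ of size $|A|/2$ and contain one fixed party.
\end{itemize}
\end{definition}

A bitstring $x\in\{0,1\}^{\cI}$ is \emph{admissible} if $D_a\subseteq D_b$ implies $x_a\leq x_b$. A \emph{distribution} is a non-negative function $\mu$ on admissible bitstrings, not necessarily normalized. We write $\av\phi=\sum_x\mu(x)\phi(x)$ and
\begin{equation}
\beta_i=\sum_{z\in\{0,1\}^{J_i}}\;\min_{y\in\{0,1\}}\mu\big(x|_{J_i}=z,\ x_{t_i}=y\big).
\end{equation}
Thus $\beta_i$ is the error of the best prediction of bit $t_i$ from the bits in $J_i$. With $J_0=\cI$, define
\begin{equation}\label{eq:Delta}
\Delta=\sum_{a\in\cI_0\cup\{*\}}d(C_a,D_a)+\big[s-\tau(K_0,D_*)\big]+\sum_{i=0}^q\sum_{b\in J_i}\tau(K_i,D_b).
\end{equation}
Every summand is non-negative on $\cC_n$, by lemma \ref{lem:neck}(iii).

\begin{proposition}\label{prop:readout}
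Fix a readout.
\begin{enumerate}
\item[(a)] For every graph model there is a distribution with $\av1=s$ such that, for all $a\in\cI_0$, $b\in\cI$ and $1\leq i\leq q$,
\begin{align}
\big|d(\emptyset,D_b)-\av{x_b}\big|&\leq\Delta,\label{eq:r1}\\
\big|d(C_a,D_b)-\av{|x_a-x_b|}\big|&\leq3\Delta,\label{eq:r2}\\
\tfrac12\tau(K_i,D_{t_i})-\beta_i&\leq(2|\cI|+2)\Delta.\label{eq:r3}
\end{align}
\item[(b)] For every distribution there is a graph model with $s=\av1$ and $\Delta=0$ for which the left sides of \eqref{eq:r1}--\eqref{eq:r3} vanish.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (a)]
Choose a neck, and abbreviate $Y_b=Y_{D_b}$ and $\epsilon_b=\epsilon_{D_b}$. Label $v\in\Gamma$ by the bitstring that records which $Y_b$, $b\in\cI$, contain it. The labels are admissible by lemma \ref{lem:neck}(iv). Let $\mu(x)$ be the total weight of the vertices labelled $x$.

We first show that $\epsilon_b\leq\Delta$. Lemma \ref{lem:neck}(i) gives $\epsilon_*\leq d(C_*,D_*)$. For any $Z\subseteq\Gamma$ we have $w(Z\sd Y_*)+w(Z\sd\bar Y_*)=s$. So \eqref{eq:two} and \eqref{eq:probe} give
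\[
2g_{K_0}(Z)\geq\sigma_{K_0}(Y_*)\geq\tau(K_0,D_*)-2d(C_*,D_*).
\]
Lemma \ref{lem:neck}(i) also gives $\tau(K_0,D_b)\geq2\min_Zg_{K_0}(Z)+2\epsilon_b-s$. Combining these,
\[
2\epsilon_b\leq\tau(K_0,D_b)+\big[s-\tau(K_0,D_*)\big]+2d(C_*,D_*)\leq2\Delta.
\]

Now \eqref{eq:r1} is \eqref{eq:probe} with $C=\emptyset$. For a control bit $a$, \eqref{eq:probe} gives $g_{C_a}(Y_a)\leq d(C_a,D_a)+\epsilon_a\leq2\Delta$. Then \eqref{eq:two} gives $|g_{C_a}(Y_b)-w(Y_a\sd Y_b)|\leq2\Delta$, and one more use of \eqref{eq:probe} proves \eqref{eq:r2}.

For \eqref{eq:r3}, divide $\Gamma$ into classes according to the bits in $J_i$. Let $Z$ be the union of the classes in which $Y_{t_i}$ has more than half the weight. Then $w(Z\sd Y_{t_i})=\beta_i$. By lemma \ref{lem:bool} and \eqref{eq:probe},
\[
\sigma_{K_i}(Z)\leq2\sum_{b\in J_i}\big[\tau(K_i,D_b)+2\Delta\big]\leq(4|\cI|+2)\Delta.
\]
Finally, \eqref{eq:probe} and \eqref{eq:two} give
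\[
\tau(K_i,D_{t_i})\leq\sigma_{K_i}(Y_{t_i})+2\Delta\leq\sigma_{K_i}(Z)+2\beta_i+2\Delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of (b)]
Append to each bitstring a bit $x_*$, splitting its weight equally between the two values. This changes none of the quantities in the statement. Regard $(t_0,J_0)=(*,\cI)$ as a further test, so that $\beta_0=\av1/2$. Let $\Gamma$ be the support of the resulting distribution, with $w_x=\mu(x)$ and $Y_b=\{x\in\Gamma:x_b=1\}$. We build $G_A$ and $G_B$ around $\Gamma$. A vertex has value $1$ if it is inside a given cut and $0$ otherwise.

\emph{Formulas.} Let $\mathcal F$ be a pairwise intersecting family of non-empty subsets of $A$, or of $B$. There is a formula of three-input majority gates, in the values of the parties of that group, that equals $1$ on every member of $\mathcal F$. This is a classical induction \cite{BP}. If $|\mathcal F|\leq2$, use a party common to all members. Otherwise, omit three different members in turn and take the majority of the three resulting formulas. Any majority formula takes opposite values on complementary sets and is $0$ on the empty set.

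To realize a formula, make each gate a new vertex joined to its three inputs by edges of equal weight. Choose this weight larger than the total weight of the other edges at the gate. This is possible if we fix the rest of the graph first and then work backwards from the output. A gate that disagrees with the majority of its inputs can be flipped to lower the weight of the cut. Hence all gates take their correct values in the minimizations defining $\tilde g_C(Y)$ and $\tilde h_D(Y)$, and their input edges contribute an amount independent of $Y$.

\emph{The graph $G_B$.} For $x\in\Gamma$, the family $\{D_b:x_b=1\}\cup\{\bar D_b:x_b=0\}$, with $b\in\cI\cup\{*\}$, is pairwise intersecting. This follows from admissibility, the incomparability of $D_*$, and the two fixed parties. Join $x$ by an edge of weight $w_x$ to the output of a formula for this family. Then
\begin{equation}\label{eq:hmodel}
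\tilde h_{D_b}(Y)=w(Y\sd Y_b)+\text{const},\qquad\tilde h_\emptyset(Y)=w(Y).
\end{equation}

\emph{The graph $G_A$.} Two subsets of size $|A|/2$ are disjoint only if they are complementary. So a formula can be given arbitrary values on the sets $C_a$ and $K_i$. A \emph{switch} is a vertex joined to the outputs of two formulas by edges of equal weight, larger than the total weight of its other edges. If the outputs agree, the switch is pinned to their value. If they disagree, the two edges contribute a constant and the switch is free. For each of the sets $C_a$ and $K_i$ separately, we can thus pin a switch to either value or leave it free.

Join each $x\in\Gamma$ to a switch $u_x$ by an edge of weight $w_x$. For each $i=0,\dots,q$ and each class $Z\subseteq\Gamma$ of bitstrings that agree on $J_i$, add two switches, called hubs. Join each of the two hubs to every $u_x$ with $x\in Z$ by an edge of weight $w_x/2$. When the two hubs are pinned to opposite values, these edges contribute a constant. We make the following choices.
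\begin{itemize}
\item For $C_a$, pin $u_x$ to $x_a$ and pin every pair of hubs to opposite values.
\item For $K_i$, leave all $u_x$ and the hubs of test $i$ free, and pin the other pairs of hubs to opposite values.
\end{itemize}
In the second case, the triangle inequality shows that it is optimal to give $u_x$ the value of the vertex $x$. Each free hub then follows the weighted majority of its class. Hence
\begin{equation}\label{eq:gmodel}
\begin{split}
\tilde g_{C_a}(Y)&=w(Y\sd Y_a)+\text{const},\\
\tilde g_{K_i}(Y)&=\sum_Z\min\{w(Z\cap Y),\,w(Z\setminus Y)\}+\text{const}.
\end{split}
\end{equation}

For $C=A$ every switch is pinned to $1$, so $\tilde g_A(Y)=w(\bar Y)$. With \eqref{eq:hmodel}, this gives $s=w(\Gamma)=\av1$, so $\Gamma$ is a neck. The normalization \eqref{eq:norm} fixes the constants in \eqref{eq:hmodel} and \eqref{eq:gmodel}. We find $\epsilon_{D_b}=0$ and $Y_{D_b}=Y_b$, so \eqref{eq:probe} yields
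\[
d(\emptyset,D_b)=w(Y_b),\qquad d(C_a,D_b)=w(Y_a\sd Y_b),\qquad\tau(K_i,D_{t_i})=2\beta_i,
\]
and $\tau(K_i,D_b)=0$ for $b\in J_i$. These hold for the bit $*$ and the test $0$ as well, so $\Delta=0$.
\end{proof}

As an example, take no tests, $\cI_0=\cI$, and pairwise incomparable sets $D_b$. Then the quantities $d(C_a,D_b)$ map the face $\Delta=0$ onto the cone of cut metrics on $|\cI|$ points, using only $O(\log|\cI|)$ parties. This resembles a Bell experiment with settings $C_a,D_b$ and hidden variable $x$ \cite{Pitowsky}. The tests give more. For instance, the single equation $\beta_i=\av{x_{t_i}}$ says that $x_{t_i}=1$ has at most half the weight in \emph{each} of the $2^{|J_i|}$ classes.

\subsection{Tape programs}

A \emph{configuration} is a bitstring $c\in\{0,1\}^m$. We write a pair $(c,c')$ as the interleaved string
\[
y=(c_1,c'_1,c_2,c'_2,\dots,c_m,c'_m).
\]
A \emph{rule} is the set of pairs defined by a list of conditions of the forms $y_j=0$, $y_j=1$ and $y_j=y_{j+1}$. A rule can thus fix bits, copy them ($c'_j=c_j$) and shift them ($c'_j=c_{j+1}$). For a function $\xi$ on pairs, put
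\[
\xi^\out(c)=\sum_{c'}\xi(c,c'),\qquad\xi^\inn(c)=\sum_{c'}\xi(c',c),\qquad|\xi|=\sum_{c,c'}\xi(c,c').
\]

\begin{definition}[Tape program]
A tape program of width $m$ has a list of unknown functions $\xi_\rho\geq0$ on pairs, each supported on a specified rule, and a list of constraints
\begin{equation}\label{eq:constraint}
\sum_\rho\big[a_\rho\,\xi_\rho^\inn(c)+b_\rho\,\xi_\rho^\out(c)\big]\leq0\qquad\text{for all }c\in\{0,1\}^m,
\end{equation}
with integer coefficients independent of $c$. Its size $r$ is the number of unknowns plus the sum of the absolute values of all coefficients. For any choice $\xi=(\xi_\rho)$ of the unknowns, $\viol(\xi)$ is the sum of the positive parts of the left sides of \eqref{eq:constraint}, over all constraints and all $c$. A solution is a choice with $\viol(\xi)=0$.
\end{definition}

An unknown supported on a union of rules is shorthand for a sum of unknowns, one for each rule. To fit a long tape into few parties we use the following lemma, proved in appendix \ref{app:zigzag}.

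\begin{lemma}[Zigzag]\label{lem:zigzag}
There is a constant $\alpha>0$ such that, for all large $k$, one can construct in time $2^{O(k)}$ a sequence $Z_1,Z_2,\dots$ of at least $\alpha2^k/\sqrt k$ distinct subsets of $\{1,\dots,k\}$, all of the same size, in which $Z_i\subseteq Z_j\cup Z_{j+1}$ only for $i\in\{j,j+1\}$.
\end{lemma}

\begin{theorem}[Embedding]\label{thm:embed}
There is a constant $\kappa$ with the following property. Take a tape program of width $m$ and size $r\geq2$, and positive integers $k,n$ with
\begin{equation}\label{eq:parties}
2^k/\sqrt k\geq\kappa(m+r),\qquad n\geq k+\kappa\log r.
\end{equation}
Then there are linear functionals $\Pi$ and $\ell_\rho$ of the $n$-party entropy vector such that:
\begin{enumerate}
\item[(a)] For every $S\in\cC_n$, some choice of the unknowns satisfies
\[
\viol(\xi)+\sum_\rho\big|\ell_\rho(S)-|\xi_\rho|\big|\leq\Pi(S).
\]
\item[(b)] For every solution $\xi$, some $S\in\cC_n$ has $\Pi(S)=0$ and $\ell_\rho(S)=|\xi_\rho|$ for all $\rho$.
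\end{enumerate}
For the least $k$ and $n$ allowed by \eqref{eq:parties}, the functionals can be computed in time polynomial in $m+r$. Their coefficients lie in $\frac14\mathbb Z$ and are polynomially bounded.
\end{theorem}

In particular, $\Pi\geq0$ is an HEI, and the $\ell_\rho$ map the face $\Pi=0$ onto the cone of totals $(|\xi_\rho|)_\rho$ of solutions.

\begin{proof}
\emph{Normal form.} Expand each constraint into terms with coefficient $\pm1$. For each such term $\xi_\rho^\bullet$, where $\bullet$ is $\inn$ or $\out$, introduce a new unknown $\zeta$ on the rule $c'=c$. Note that $\zeta^\inn=\zeta^\out$. Impose $\zeta^\bullet\leq\xi_\rho^\bullet$ and $\xi_\rho^\bullet\leq\zeta^\bullet$, and replace the term by $\zeta^\out$. Every old solution extends to a new one, and by the triangle inequality the old violation is at most the new one. So it suffices to treat programs with at most $r$ unknowns and $q\leq3r$ constraints, the $i$-th of which reads
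\begin{equation}\label{eq:normal}
\sum_{\rho\in P_i}\xi_\rho^\bullet(c)\leq\sum_{\rho\in Q_i}\xi_\rho^\bullet(c).
\end{equation}
Here $P_i$ and $Q_i$ are disjoint, and $\bullet$ depends only on $i$.

\emph{The readout.} The control bits are $e_\rho$ for each unknown and $p_i,f_i$ for each constraint. The other bits are $y_1,\dots,y_{2m}$ and $o_1,\dots,o_{2m-1}$. We use the same symbol for a bit and its value. Test $i$ has $t_i=p_i$. Its set $J_i$ consists of $f_i$ together with the bits of $c$ if $\bullet=\out$, or the bits of $c'$ if $\bullet=\inn$.

Using lemma \ref{lem:zigzag}, assign $Z_j$ to $y_j$ and $Z_j\cup Z_{j+1}$ to $o_j$. Assign distinct later members of the sequence to the control bits and to $*$. Add one party to all these sets, and another party to $B$ but to none of the sets. The only inclusions are those of $Z_j$ and $Z_{j+1}$ in their union. Hence a bitstring is admissible exactly when $o_j\geq\max(y_j,y_{j+1})$ for all $j$. The group $A$ must supply $O(r)$ subsets of half its size, for which $O(\log r)$ parties suffice. So the readout exists under \eqref{eq:parties} if $\kappa$ is large. Any spare parties are put in $B$, outside all the assigned sets.

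\emph{The functionals.} Let $\lambda_\rho$ be a sum with one term for each condition in the rule of $\xi_\rho$. The term is $y_j$ for the condition $y_j=0$, it is $1-y_j$ for $y_j=1$, and it is $2o_j-y_j-y_{j+1}$ for $y_j=y_{j+1}$. Put
\begin{equation}
\psi=\Big(1-\sum_\rho e_\rho\Big)^2+\sum_i\Big(p_i-\sum_{\rho\in P_i}e_\rho\Big)^2+\sum_i\Big(f_i-\sum_{\rho\in P_i\cup Q_i}e_\rho\Big)^2+\sum_\rho e_\rho\lambda_\rho.
\end{equation}
On admissible bitstrings $\psi$ is a non-negative integer. If $\psi=0$, then exactly one $e_\rho$ equals $1$, the string $y$ obeys the rule of $\xi_\rho$, and $p_i,f_i$ indicate whether $\rho$ lies in $P_i$ and in $P_i\cup Q_i$. For a distribution $\mu$, define
\begin{equation}
\chi_i=\av{p_i}-\beta_i=\sum_z\big[\mu(x|_{J_i}=z,\,p_i=1)-\mu(x|_{J_i}=z,\,p_i=0)\big]_+
\end{equation}
and $\Psi=\av\psi+\sum_i\chi_i$.

Every quadratic monomial of $\psi$ contains a control bit, and $2x_ax_b=x_a+x_b-|x_a-x_b|$. Hence $\Psi+\sum_i\beta_i$ is a linear combination of $\av1$, $\av{x_b}$ and $\av{|x_a-x_b|}$ with $a\in\cI_0$. In the resulting expression for $\Psi$, replace these by $s$, $d(\emptyset,D_b)$ and $d(C_a,D_b)$, and replace $\beta_i$ by $\frac12\tau(K_i,D_{p_i})$. This defines an entropy functional $\hat\Psi$. Since the $\beta_i$ enter with negative sign, the distribution of proposition \ref{prop:readout}(a) satisfies
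\[
\Psi\leq\hat\Psi+\Lambda\Delta,
\]
where $\Lambda$ is an integer polynomial in $m+r$ and independent of the graph. Set
\begin{equation}
\Pi=4r\big[\hat\Psi+(\Lambda+1)\Delta\big],\qquad\ell_\rho=d(\emptyset,D_{e_\rho}).
\end{equation}
The claims about coefficients and computation follow from these formulas, since $2^n$ is polynomial in $m+r$ for the least allowed $n$.

\emph{Part (a).} Take $\mu$ from proposition \ref{prop:readout}(a). Let $\xi_\rho(y)$ be the weight of the bitstrings that have the given $y$, $e_\rho=1$ and $\psi=0$. The discarded bitstrings have weight at most $\av\psi$. So \eqref{eq:r1} gives $\big|\ell_\rho-|\xi_\rho|\big|\leq\Delta+\av\psi$. Apart from discarded weight, the two sides of \eqref{eq:normal} are the weights of $p_i=1$ and $p_i=0$ in the class of test $i$ given by $f_i=1$ and the configuration $c$. Constraint $i$ therefore contributes at most $\chi_i+\av\psi$ to the violation. The left side in (a) is thus at most $4r\Psi+r\Delta\leq\Pi$.

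\emph{Part (b).} For each $\rho$ and each $y$ in its rule, put weight $\xi_\rho(y)$ on the bitstring with that $y$, with $o_j=\max(y_j,y_{j+1})$, and with the control bits that correspond to $\rho$. Then $\av\psi=0$. Classes with $f_i=0$ have $p_i=0$, and classes with $f_i=1$ obey \eqref{eq:normal}, so $\chi_i=0$. The graph of proposition \ref{prop:readout}(b) has $\Delta=0$, $\hat\Psi=\Psi=0$ and $\ell_\rho=|\xi_\rho|$.
\end{proof}

\section{Holographic entropy inequalities from tape programs}\label{sec:apps}

\subsection{Deciding validity}

We encode an alternating computation as a flow. This is a succinct analogue of the reduction from Horn satisfiability to linear programming \cite{DLR}.

\begin{proof}[Proof of theorem \ref{thm:exp}]
The problem is in EXPTIME by theorem \ref{thm:real}. For hardness, recall that alternating linear space equals deterministic time $2^{O(L)}$ on inputs of length $L$ \cite{CKS}. So there is a fixed one-tape alternating Turing machine, working in linear space, whose language is EXPTIME-complete. We may assume that each non-halting configuration has two moves, numbered $0$ and $1$, which may coincide.

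Given an input, encode the machine configurations in $m=O(L)$ bits. Each cell stores its symbol and, if the head is there, the state. A move with a given head position and given contents of the neighbouring cells is a rule: it fixes $c$ and $c'$ near the head and copies the other bits. For $b\in\{0,1\}$, let $\cT_b$ consist of move $b$ from universal states and both moves from existential states. Each $\cT_b$ is a union of $O(m)$ rules.

Call a bitstring accepting if one of its cells carries the accepting state. Let $\cW$ be the least set that contains the accepting bitstrings and every $c$ that has both a $\cT_0$-successor and a $\cT_1$-successor in $\cW$. Successors of genuine machine configurations are genuine. So the machine accepts exactly when its initial configuration $c^0$ lies in $\cW$.

Take unknowns $\xi_0$ on $\cT_0$, $\xi_1$ on $\cT_1$, $\xi_{\rm acc}$ on the pairs $(c,c)$ with $c$ accepting, and $\xi_{\rm st}$ on the single pair $(c^0,c^0)$. Impose
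\begin{equation}\label{eq:atm}
\xi_{\rm st}^\inn+\xi_0^\inn+\xi_1^\inn\leq\xi_b^\out+\xi_{\rm acc}^\out,\qquad b=0,1.
\end{equation}
This tape program has size $O(m)$. Apply theorem \ref{thm:embed}, with $n=O(\log m)$. We claim that
\begin{equation}\label{eq:hard}
\Pi\geq\ell_{\rm st}
\end{equation}
is an HEI if and only if $c^0\notin\cW$.

If $c^0\in\cW$, there is a finite binary tree labelled by configurations, with root $c^0$ and accepting leaves, in which child $b$ of each internal node is a $\cT_b$-successor. Let $\xi_b(c,c')$ count its edges of type $b$ from $c$ to $c'$, let $\xi_{\rm acc}(c,c)$ count its leaves labelled $c$, and let $|\xi_{\rm st}|=1$. At each $c$, both sides of \eqref{eq:atm} count the nodes labelled $c$. Theorem \ref{thm:embed}(b) gives a graph with $\Pi=0$ and $\ell_{\rm st}=1$, which violates \eqref{eq:hard}.

If $c^0\notin\cW$, take any choice of the unknowns. Each $c\notin\cW$ has $\xi_{\rm acc}^\out(c)=0$, and has an index $b(c)$ such that no $\cT_{b(c)}$-successor of $c$ lies in $\cW$. Therefore
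\[
\sum_{c\notin\cW}\xi_{b(c)}^\out(c)\leq\sum_{c\notin\cW}\big[\xi_0^\inn(c)+\xi_1^\inn(c)\big].
\]
Summing the difference of the two sides of \eqref{eq:atm}, with $b=b(c)$, over $c\notin\cW$ gives $|\xi_{\rm st}|\leq\viol(\xi)$. Theorem \ref{thm:embed}(a) now implies \eqref{eq:hard} on all of $\cC_n$.

Multiplied by $4$, inequality \eqref{eq:hard} takes the form \eqref{eq:ineq} with polynomially many terms. Adding $m$ equal terms to both sides ensures $n=O(\log M)$. Since EXPTIME is closed under complement, the theorem follows.
\end{proof}

\subsection{Counting facets and extreme rays}

We now build a tape program of constant size whose totals form a cone over a polygon with $2^{2^{\Omega(m)}}$ vertices. A binary counter supplies exponentially many stages, and each stage doubles the number of sides of the upper boundary. The doubling uses a deformed cube in the style of Klee and Minty \cite{KM} and the tent-map expansion of the parabola, as in \cite{Yarotsky}.

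\begin{lemma}\label{lem:tent}
Let $\theta(z)=2\min(z,1-z)$. For $z_0\in[0,1]$, let $\Phi_t(z_0)$ be the maximum of $\sum_{j=1}^t4^{-j}z_j$ subject to $0\leq z_j\leq\theta(z_{j-1})$. Then $\Phi_t$ is the piecewise linear interpolation of $z(1-z)$ at the multiples of $2^{-t}$.
\end{lemma}

\begin{proof}
This holds for $\Phi_0=0$. If it holds for $t-1$, then the slopes of $\Phi_{t-1}$ lie in $[-1,1]$, so $z+\Phi_{t-1}(z)$ is non-decreasing. Hence $\Phi_t(z)=\frac14[\theta(z)+\Phi_{t-1}(\theta(z))]$. The map $\theta$ sends each grid interval of length $2^{-t}$ affinely onto one of length $2^{1-t}$, so $\Phi_t$ is affine on it. At grid points, $\Phi_t(z)=\frac14\theta(z)(2-\theta(z))=z(1-z)$.
\end{proof}

\begin{proposition}\label{prop:polygon}
For all large $n$, a face of $\cC_n$ maps linearly onto a three-dimensional cone with $2^t+1$ extreme rays, where $\log t=\Omega(2^n/\sqrt n)$.
\end{proposition}

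\begin{proof}
Let a configuration consist of a carry bit $\gamma$, a digit track $a_1\cdots a_L$ and a marker track $b_1\cdots b_L$, so that $m=2L+1$. A \emph{step} deletes $a_1$ and $b_1$ and appends one entry to each track, as follows.
\begin{itemize}
\item If $b_1=0$, append the digit $a_1\oplus\gamma$ and the marker $0$. The new carry is $a_1\gamma$.
\item If $b_1=1$ and $\gamma=0$, append the digit $0$ and the marker $1$. The new carry is $1$.
\item If $b_1=\gamma=1$, there is no step.
\end{itemize}
The steps form a union of six rules, one for each allowed value of $(\gamma,a_1,b_1)$. Let $c^0$ have $\gamma=1$, all digits $0$, and a single marker in the last position. Each round of $L$ steps adds one to a binary number with $L-1$ digits, and the process stops when that number overflows. So the run $c^0,c^1,\dots,c^t$ is finite, its configurations are distinct, and $t\geq2^{L-1}$.

Take unknowns $\omega,\nu$ on the steps and $\omega_0,\nu_0$ on the single pair $(c^0,c^0)$. Impose
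\begin{equation}\label{eq:counter}
4\omega^\out\leq\omega^\inn+\omega_0^\inn,\qquad
2\nu^\out\leq\nu^\inn+\nu_0^\inn,\qquad
2\nu^\out+\nu^\inn+\nu_0^\inn\leq\omega^\inn+\omega_0^\inn.
\end{equation}
A step that ends off the run also starts off the run. Summing the first constraint over the configurations off the run shows that the total of $\omega$ on steps starting there is at most a quarter of itself, and so is zero. The second constraint gives the same conclusion for $\nu$.

Regard $\omega_0,\nu_0$ as numbers, and let $\omega_j,\nu_j$ be the values on the step $(c^{j-1},c^j)$. What remains of \eqref{eq:counter} is
\[
4\omega_j\leq\omega_{j-1},\qquad2\nu_j\leq\nu_{j-1},\qquad2\nu_j+\nu_{j-1}\leq\omega_{j-1}\qquad(1\leq j\leq t),
\]
together with $\nu_t\leq\omega_t$. If $\omega_0=0$, everything vanishes. If $\omega_0=1$, then $\omega_j\leq4^{-j}$, and taking equality only weakens the conditions on $\nu$. With $z_j=4^j\nu_j$, those conditions become $z_0\in[0,1]$ and $0\leq z_j\leq\theta(z_{j-1})$. By lemma \ref{lem:tent}, the pairs $(\nu_0,|\nu|)$ fill the polygon between the horizontal axis and the graph of $\Phi_t$. This polygon has $2^t+1$ vertices.

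By theorem \ref{thm:embed}, the cone of triples $(\omega_0,\nu_0,|\nu|)$ is a linear image of the face $\Pi=0$. The size of the program does not depend on $L$. So \eqref{eq:parties} allows $k=n-O(1)$ and $L=\Theta(2^n/\sqrt n)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:size}]
Extreme rays of a face are extreme rays of the cone, and their images generate the image of the face. Proposition \ref{prop:polygon} therefore gives $\log\log E_n=\Omega(2^n/\sqrt n)$. We next bound each of the four quantities by the following one.

An extreme ray is determined by $2^n-2$ facets that contain it, so $E_n\leq F_n^{2^n}$.

The star graph with unit weights has $1\leq S(X)\leq n$ for every non-empty $X$ not containing $O$. So every HEI has $N\leq nM$. The coefficients of a facet inequality are thus integers of absolute value at most $nM_n$, and $F_n\leq(2nM_n+1)^{2^n}$.

Put $v=V_n$ and $p=\binom v2$, and consider weights on the complete graph with $v$ vertices. The hyperplanes $|\partial W|=|\partial W'|$ divide the orthant $\mathbb R_{\geq0}^p$ into cones on which the entropy vector is linear. So every extreme ray of $\cC_n$ is the image of an extreme ray of one of these cones. Such a ray solves a linear system with coefficients $0,\pm1$. By Cramer's rule it has an integer generator with entries at most $p!$, whose entropies are integers at most $p\cdot p!=2^{O(v^3)}$. A facet is spanned by $2^n-2$ of these entropy vectors. A second use of Cramer's rule gives $\log M_n=O(2^nV_n^3)$.

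Finally, every point of $\cC_n$ has a graph model with $2^{O(2^n/\sqrt n)}$ vertices \cite{KR}, \cite[section 2.1]{AHC}. Altogether,
\begin{align*}
\Omega(2^n/\sqrt n)\leq\log\log E_n&\leq\log\log F_n+n\leq\log\log M_n+O(n)\\
&\leq3\log V_n+O(n)\leq O(2^n/\sqrt n).\qedhere
\end{align*}
\end{proof}

\section{Discussions}\label{sec:disc}

\subsection{Complexity}

\begin{itemize}
\item Algorithm \ref{alg:all} halves the leading exponent of \cite{BFN} and also finds the HEIs that have no contraction map. The inequalities used for the lower bound in theorem \ref{thm:enum} do have contraction maps, so the exponent is optimal for the original problem of \cite{BFN} too.
\item By theorem \ref{thm:exp} and the time hierarchy theorem, there is a $\delta>0$ such that no algorithm decides validity in time $2^{O(L^\delta)}$ on inputs of length $L$. This needs no unproved assumption. The exponential cost of the linear program of \cite{GHHS} can thus be reduced at most polynomially in the exponent.
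\item Unless $\mathrm{NP}=\mathrm{EXPTIME}$, no proof method gives every HEI a certificate of polynomial length that can be checked in polynomial time.
\end{itemize}

\subsection{Comparing the two classifications}

It was suggested in \cite{BFN} that the HEC be reorganized by $M$. Theorem \ref{thm:size} shows how far apart the two orderings are: some facets of $\cC_n$ first appear at $M=2^{2^{\Theta(2^n/\sqrt n)}}$. The small coefficients of the known facets are therefore not typical at large $n$. By counting, any scheme for naming the facets needs names of doubly exponential length for almost all of them. Passing to orbits under the $(n+1)!$ permutations of the parties does not change these estimates.

\subsection{Sizes of graph models}

The bound on $V_n$ gives a negative answer to \cite[Problem 1]{AHC}, already for extreme rays. In the language of \cite{HKNR}, some graphs with $k$ terminals have no mimicking network with fewer than $2^{\Omega(2^k/\sqrt k)}$ vertices. No restriction is placed on how the network is built, and the bound matches that of \cite{KR} up to the constant in the exponent.

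\subsection{What remains open?}

The list $\cH_M$ contains redundant inequalities, as does the list sought in \cite{BFN}. We have not determined how many of its members are facets, and those might be listed faster. We have also not determined the complexity of testing whether a given vector lies in $\cC_n$, which is the other half of \cite[Problem 2]{AHC}. Our constants are large, so theorem \ref{thm:size} says nothing about $n=6$ or $7$. Finally, all the results concern the static RT cone.

\appendix

\section{A long zigzag of subsets}\label{app:zigzag}

Sequences as in lemma \ref{lem:zigzag} are closely related to induced paths in the middle levels of the Boolean lattice. For those, Ning \cite{Ning} obtained length $\Omega(2^k/k^{5/2})$. The exponent in theorem \ref{thm:size} requires the order $2^k/\sqrt k$, which is the largest possible for distinct sets of equal size.

\begin{proof}[Proof of lemma \ref{lem:zigzag}]
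Identify sets with binary words. The \emph{height} of a word is its number of ones minus its number of zeros. Fix a large constant $i_0$. Call a word \emph{tame} if each prefix of length $i\geq i_0$ has height at most $i/2$ in absolute value. For even $k'\geq i_0$, let $\Sigma$ be the set of tame words of length $k'$ and height $0$. By Hoeffding's inequality for sampling without replacement \cite{Hoeffding}, a random word of height $0$ fails the condition at length $i$ with probability at most $2e^{-i/8}$. So $|\Sigma|\geq\frac12\binom{k'}{k'/2}$ when $i_0$ is large.

For $i\geq i_0-1$ and $h\equiv i\pmod2$ with $|h|\leq i/2$, define a word $P_{i,h}$ as follows. Write $(i,h)$ in a fixed prefix-free code with $O(\log i)$ bits, and replace each $0$ by $01$ and each $1$ by $10$. Pad with copies of $01$ up to length $i-|h|$, which is possible when $i_0$ is large. Finish with $|h|$ equal letters, chosen so that the height is $h$. The word $P_{i,h}$ has length $i$ and is tame.

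Define a graph on $\Sigma$ with two kinds of coloured edges.
\begin{itemize}
\item Join $P_{i,h}01U$ to $P_{i,h}10U$ whenever both lie in $\Sigma$. All these edges get the same colour.
\item Join $PU$ to $P'U$ whenever both lie in $\Sigma$ and $P\neq P'$ have length $i_0$. This edge gets the colour $\{P,P'\}$.
\end{itemize}
The number of colours is bounded independently of $k'$.

\emph{The graph is connected.} We show by induction on $j\geq i_0$ that two words of $\Sigma$ that agree after position $j$ are connected. For $j=i_0$, use an edge of the second kind. For $j>i_0$, the only new case is that of words $X0U$ and $X'1U$, where $X,X'$ have length $j-1$. Their prefixes of length $j$ have a common height $h$, so $X$ and $X'$ have heights $h+1$ and $h-1$. Tameness gives $|h|+1\leq(j-1)/2$. Hence $P=P_{j-2,h}$ is defined, and $P10U$ and $P01U$ lie in $\Sigma$. These two words are adjacent, and by induction they are connected to $X0U$ and $X'1U$ respectively.

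\emph{Edges of one colour are separated.} We claim that if $XX'$ is an edge, and $X''\subseteq X\cup X'$ is an end of an edge of the same colour, then the two edges coincide. For the first kind, $X\cup X'=P_{i,h}11U$, and the second edge has some prefix $P_{i',h'}$. If $(i',h')\neq(i,h)$, then the codes differ in some bit. At the corresponding two positions, one word reads $01$ and the other $10$, which contradicts the inclusion. So the prefixes agree. The suffix of $X''$ is then contained in $U$ and has the same height, so it equals $U$. For the second kind, the colour determines the two prefixes, which have equal height, and the same argument applies to the suffix. In particular, no vertex lies on two edges of one colour.

\emph{The sequence.} Take a rooted spanning tree and walk around it, crossing each edge once downwards and once upwards. Add to the ground set one new element, a tag, for each pair of a colour and a direction. For each crossing from $X$ to $X'$ with tag $\eta$, list the sets $X\cup\{\eta\}$ and $X'\cup\{\eta\}$.

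The listed sets have equal size, and by the claim they are distinct. The union of two consecutive sets has one of the forms $X\cup X'\cup\{\eta\}$ and $X'\cup\{\eta,\eta'\}$. The first contains no third listed set, by the claim. The second contains none because all words of $\Sigma$ have the same size. The list has $4(|\Sigma|-1)$ members. The number of tags is constant, so we may take $k'=k-O(1)$, which gives the stated length. Every step takes time $2^{O(k)}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} H.~Araki and E.~H.~Lieb, \emph{Entropy inequalities}, Commun. Math. Phys. \textbf{18} (1970) 160.

\bibitem{LR} E.~H.~Lieb and M.~B.~Ruskai, \emph{Proof of the strong subadditivity of quantum-mechanical entropy}, J. Math. Phys. \textbf{14} (1973) 1938.

\bibitem{RT} S.~Ryu and T.~Takayanagi, \emph{Holographic derivation of entanglement entropy from AdS/CFT}, arXiv:hep-th/0603001.

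\bibitem{MMI} P.~Hayden, M.~Headrick and A.~Maloney, \emph{Holographic mutual information is monogamous}, arXiv:1107.2940.

\bibitem{HEC} N.~Bao, S.~Nezami, H.~Ooguri, B.~Stoica, J.~Sully and M.~Walter, \emph{The holographic entropy cone}, arXiv:1505.07839.

\bibitem{AHC} D.~Avis and S.~Hern\'andez-Cuenca, \emph{On the foundations and extremal structure of the holographic entropy cone}, arXiv:2102.07535.

\bibitem{five} S.~Hern\'andez-Cuenca, \emph{Holographic entropy cone for five regions}, arXiv:1903.09148.

\bibitem{six} S.~Hern\'andez-Cuenca, V.~E.~Hubeny and H.~F.~Jia, \emph{Holographic entropy inequalities and multipartite entanglement}, arXiv:2309.06296.

\bibitem{CLY} B.~Czech, Y.~Liu and B.~Yu, \emph{Two infinite families of facets of the holographic entropy cone}, arXiv:2401.13029.

\bibitem{JC} X.-X.~Ju and B.~Czech, \emph{Not all holographic entropy inequalities are free of area law ultraviolet divergences}, arXiv:2611.21726.

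\bibitem{BFN} N.~Bao, K.~Furuya and J.~Naskar, \emph{Towards a complete classification of holographic entropy inequalities}, arXiv:2409.17317.

\bibitem{BFN2} N.~Bao, K.~Furuya and J.~Naskar, \emph{On the completeness of contraction map proof method for holographic entropy inequalities}, arXiv:2506.18086.

\bibitem{GHHS} G.~Grimaldi, M.~Headrick, V.~E.~Hubeny and P.~Shteyner, \emph{Real contraction maps and holographic entropy inequalities}, arXiv:2612.19239.

\bibitem{HKNR} T.~Hagerup, J.~Katajainen, N.~Nishimura and P.~Ragde, \emph{Characterizing multiterminal flow networks and computing flows in networks of small treewidth}, J. Comput. Syst. Sci. \textbf{57} (1998) 366.

\bibitem{KR} A.~Khan and P.~Raghavendra, \emph{On mimicking networks representing minimum terminal cuts}, Inf. Process. Lett. \textbf{114} (2014) 365.

\bibitem{KRika} R.~Krauthgamer and I.~Rika, \emph{Mimicking networks and succinct representations of terminal cuts}, Proc. SODA 2013.

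\bibitem{KPZ} N.~Karpov, M.~Pilipczuk and A.~Zych-Pawlewicz, \emph{An exponential lower bound for cut sparsifiers in planar graphs}, arXiv:1706.06086.

\bibitem{Harper} L.~H.~Harper, \emph{Optimal assignments of numbers to vertices}, J. SIAM \textbf{12} (1964) 131; S.~Hart, \emph{A note on the edges of the $n$-cube}, Discrete Math. \textbf{14} (1976) 157.

\bibitem{Megiddo} N.~Megiddo, \emph{Optimal flows in networks with multiple sources and sinks}, Math. Program. \textbf{7} (1974) 97.

\bibitem{FH} M.~Freedman and M.~Headrick, \emph{Bit threads and holographic entanglement}, arXiv:1604.00354.

\bibitem{BP} K.~A.~Baker and A.~F.~Pixley, \emph{Polynomial interpolation and the Chinese remainder theorem for algebraic systems}, Math. Z. \textbf{143} (1975) 165.

\bibitem{Pitowsky} I.~Pitowsky, \emph{Correlation polytopes: their geometry and complexity}, Math. Program. \textbf{50} (1991) 395.

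\bibitem{DLR} D.~Dobkin, R.~J.~Lipton and S.~Reiss, \emph{Linear programming is log-space hard for P}, Inf. Process. Lett. \textbf{8} (1979) 96.

\bibitem{CKS} A.~K.~Chandra, D.~C.~Kozen and L.~J.~Stockmeyer, \emph{Alternation}, J. ACM \textbf{28} (1981) 114.

\bibitem{KM} V.~Klee and G.~J.~Minty, \emph{How good is the simplex algorithm?}, in \emph{Inequalities III}, Academic Press (1972) 159.

\bibitem{Yarotsky} D.~Yarotsky, \emph{Error bounds for approximations with deep ReLU networks}, arXiv:1610.01145.

\bibitem{Ning} B.~Ning, \emph{Kohayakawa's conjecture and clique coverings of complements of paths and cycles}, arXiv:2608.11132.

\bibitem{Hoeffding} W.~Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. \textbf{58} (1963) 13.

\end{thebibliography}

\end{document}
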